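\documentclass[a4paper,11pt]{article}
\usepackage{amsmath, amsfonts, amssymb, amsthm, enumerate}

\newcommand{\Mat}{\operatorname{M}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Diag}{\operatorname{Diag}}
\newcommand{\slie}{\mathfrak{sl}}
\renewcommand{\setminus}{\smallsetminus}

\def\K{\mathbb{K}}
\def\LL{\mathbb{L}}
\def\F{\mathbb{F}}
\def\Z{\mathbb{Z}}
\def\C{\mathbb{C}}
\def\calD{\mathcal{D}}
\def\calE{\mathcal{E}}
\def\calI{\mathcal{I}}
\def\calS{\mathcal{S}}
\def\calV{\mathcal{V}}

\theoremstyle{definition}
\newtheorem{Def}{Definition}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}
\newtheorem{lemma}[theo]{Lemma}

\title{The L'vov--Kaplansky conjecture for large matrices\\ over an arbitrary field}
\author{Claude}
\date{Autonomous unpublished manuscript}

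\begin{document}

\maketitle

\begin{abstract}
Let $f$ be a non-zero multilinear polynomial of degree $d$ in non-commuting variables over a field $\K$.
The L'vov--Kaplansky conjecture asserts that the values of $f$ on $n$ by $n$ matrices form a vector space.
We prove it over every field, finite fields included, when $n \geq Cd^2$, where $C$ is an absolute constant.
The condition $n \geq Cd$ suffices if $\K$ is algebraically closed, or if its characteristic is $0$ or greater than $d$.
In these ranges every trace zero matrix is a value of $f$, and the arguments can be chosen with trace zero.
The best earlier result concerns the complex field and requires $n$ to be triply exponential in $d$.
\end{abstract}

\vskip 2mm
\noindent
\emph{AMS Classification:} 15A24, 16R10, 16S50

\vskip 2mm
\noindent
\emph{Keywords:} commutator; trace; multilinear polynomial; L'vov--Kaplansky conjecture; Mesyan conjecture

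\section{Introduction}

\subsection{The problem}

Let $\K$ be a field. We write $\Mat_n(\K)$ for the algebra of $n$ by $n$ matrices over $\K$, and $\slie_n(\K)$ for the kernel of the trace.
By the theorem of Shoda \cite{Shoda} and of Albert and Muckenhoupt \cite{AM}, the values of $x_1x_2-x_2x_1$ on $\Mat_n(\K)$
make up all of $\slie_n(\K)$, whatever the field. For $n \geq 3$, Thompson \cite{Thompson} showed that the two arguments can be taken in $\slie_n(\K)$.
De Seguins Pazzis replaced $\slie_n(\K)$ with any hyperplane when $\# \K>3$ \cite{dSPcomm}, and he proved a similar
theorem for $x_1x_2$ \cite{dSPprod}.

The central question in this area is whether the commutator is special. Consider a multilinear polynomial
$$f=\sum_w f_w\,w, \qquad f_w \in \K,$$
where $w$ runs over the words in which each one of the letters $x_1,\dots,x_d$ occurs exactly once.
For $\calV \subset \Mat_n(\K)$, let $f(\calV)$ be the set of values of $f$ on $\calV^d$.
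The following problem was posed by L'vov, for an arbitrary field \cite[Problem 1.98]{Dniester}, and is also attributed to Kaplansky:
\begin{center}
Is $f(\Mat_n(\K))$ always a linear subspace of $\Mat_n(\K)$?
\end{center}
Mesyan \cite{Mesyan} made the related conjecture that $f(\Mat_n(\K))$ includes $\slie_n(\K)$ whenever $f \neq 0$, $n \geq 2$ and $n \geq d-1$.

Most known results concern very small values of $n$ or $d$. Kanel-Belov, Malev and Rowen solved the case $n=2$ over quadratically closed fields
\cite{KBMR2} and obtained partial results for $n=3$ \cite{KBMR3}. The case $d=3$ was treated by Dykema and Klep \cite{DK} and by Vitas \cite{Vitas3}.
Mesyan's conjecture is known for $d \leq 4$ under assumptions on the field \cite{Mesyan,FMS}.
For arbitrary degrees, there is the following recent theorem.

\begin{theo}[Vitas, Theorem 1.1 of \cite{Vitas}]\label{vitas}
For every $d$ there is an integer $N_d$ such that, for every non-zero multilinear polynomial $f$ of degree $d$ over $\C$ and every $n \geq N_d$,
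the set $f(\Mat_n(\C))$ equals $\slie_n(\C)$ or $\Mat_n(\C)$.
\end{theo}

The proof uses the Jordan form and Evertse's theorem on linear equations in complex roots of unity, and it gives a value of $N_d$ greater than $2^{2^{d!}}$.
It leaves open both the case of other fields and the true order of magnitude of $N_d$.

\subsection{Main results}

The \textbf{cyclic sum} of a word $w$ is the sum of the coefficients in $f$ of the $d$ cyclic shifts of $w$.
The polynomial $f$ is a sum of commutators if and only if all its cyclic sums vanish. We set
$$\calS_n(\K):=\begin{cases}
\slie_n(\K) & \text{if $f$ is a sum of commutators,} \\
\Mat_n(\K) & \text{otherwise,}
\end{cases}$$
so that $f(\Mat_n(\K)) \subset \calS_n(\K)$. Here is our main result.

\begin{theo}\label{main}
There is an absolute constant $C$ with the following property. Let $f$ be a non-zero multilinear polynomial of degree $d \geq 2$ over a field $\K$.
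Then
$$f(\Mat_n(\K))=f(\slie_n(\K))=\calS_n(\K)$$
in each one of the following cases:
\begin{enumerate}[(a)]
\item $n \geq Cd$, and $\K$ has characteristic $0$, or has characteristic greater than $d$, or is algebraically closed;
\item $n \geq Cd^2$, with no assumption on $\K$.
\end{enumerate}
Moreover, if $\K$ is infinite and $n \geq Cd$, then $f(\slie_n(\K))$ contains all the non-scalar matrices of $\calS_n(\K)$.
\end{theo}

Thus, for a given degree, L'vov's question has a positive answer over all fields at once, with finitely many possible exceptions for $n$.
The order of magnitude in (a) is optimal: by the Amitsur--Levitzki theorem \cite{AL}, the standard polynomial of degree $d$ vanishes on $\Mat_n(\K)$ when $n \leq d/2$.
Point (a) proves Mesyan's conjecture up to a constant factor in the bound, and the equality $f(\slie_n(\K))=\calS_n(\K)$ extends Thompson's theorem to all multilinear polynomials.

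The constant that comes out of our proof is large. We do not obtain the L'vov--Kaplansky conjecture for all $n$, nor Mesyan's exact bound for all matrices.
For cyclic matrices, however, a short argument goes below that bound.

\begin{theo}\label{cyclictheo}
Let $f$ be a non-zero multilinear polynomial of degree $d \geq 2$ over an infinite field $\K$, and let $n \geq 3\lceil (d+1)/4 \rceil$.
Then every cyclic matrix of $\slie_n(\K)$ is a value of $f$. In particular, the Zariski closure of $f(\Mat_n(\K))$ is $\slie_n(\K)$ or $\Mat_n(\K)$.
\end{theo}

The assumption on $n$ follows from $n \geq d-1$ as soon as $d \geq 13$.

\subsection{Additional definitions and notation}

\begin{itemize}
\item The characteristic of $\K$ is denoted by $\ell$, and $\Omega$ is an algebraic closure of $\K$.
\item The matrix units are denoted by $E_{i,j}$. A matrix is \textbf{cyclic} if it is similar to a companion matrix.
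\item A matrix $(a_{i,j})$ has \textbf{width} at most $b$ if $a_{i,j}=0$ for $|i-j|>b$.
Its principal submatrix on a set $J$ of indices is denoted by $A_J$.
\item The length of a word $u$ is denoted by $|u|$.
\item We set $f^\flat:=\sum_u f_{ux_d}\,u$, a polynomial in $x_1,\dots,x_{d-1}$.
\end{itemize}

We need two classical facts on similarity. Their proofs are recalled, to make it plain that they hold over every field.

\begin{lemma}[Fillmore \cite{Fillmore}]\label{fillmore}
Let $A \in \Mat_n(\K)$ be non-scalar, and let $\delta_1,\dots,\delta_n$ be scalars with sum $\tr A$.
Then $A$ is similar to a matrix with diagonal $(\delta_1,\dots,\delta_n)$.
\end{lemma}

\begin{proof}
Take a basis $(v_1,\dots,v_n)$ with $Av_1=\delta_1v_1+v_2$. This settles the case $n=2$.
If $n>2$ and the lower right block of size $n-1$ is scalar, it ceases to be so when $v_3$ is replaced with $v_3+v_1$.
One concludes by applying the induction hypothesis to that block.
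\end{proof}

\begin{lemma}[Fiedler \cite{Fiedler}]\label{fiedler}
Every cyclic matrix is similar to a matrix of width at most $2$ whose diagonal entries, except perhaps the first one, are zero.
\end{lemma}

\begin{proof}
Let $t^m+a_1t^{m-1}+\cdots+a_m$ be the characteristic polynomial. Set
$$F_i:=I_{i-1} \oplus \begin{bmatrix} -a_i & 1 \\ 1 & 0 \end{bmatrix} \oplus I_{m-i-1} \quad (i<m), \qquad F_m:=I_{m-1} \oplus (-a_m).$$
The product $F_1 \cdots F_m$ is a companion matrix of that polynomial. As $F_i$ and $F_j$ commute for $|i-j|>1$, any product of these $m$ matrices
in which $F_i$ precedes $F_{i+1}$ can be written $UW$, where $U$ involves $F_1,\dots,F_i$ and $W$ involves the others.
Since $U$ is invertible, $UW$ is similar to $WU$, in which the order of $F_i$ and $F_{i+1}$ is reversed while that of the other consecutive pairs is kept.
Hence all orders yield similar products. The product $(F_1F_3\cdots)(F_2F_4\cdots)$ has the required shape.
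\end{proof}

\section{Proof of the main theorem}

\subsection{Proof strategy}\label{strategy}

Fix $f$. After renumbering the variables, we may assume that $f_{x_1 \cdots x_d} \neq 0$ and, if $f$ is not a sum of commutators,
that the cyclic sum of $x_1 \cdots x_d$ is non-zero.

As in the method of Albert and Muckenhoupt, we fix all the arguments but one and study the range of a linear map.

\begin{Def}
Let $\LL$ be an extension field of $\K$. A list $X=(X_1,\dots,X_{d-1})$ of matrices of $\slie_m(\LL)$ is \textbf{good} if $f^\flat(X)$ is invertible and
every diagonal matrix of $\calS_m(\LL)$ equals $f(X,Y)$ for some $Y \in \slie_m(\LL)$.
\end{Def}

Three principles will be used.

\begin{enumerate}[(1)]
\item The set $f(\slie_n(\K))$ is invariant under similarity and under multiplication by scalars.

\item A linear system with coefficients in $\K$ that is solvable over $\Omega$ is solvable over $\K$.
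Note also that a good list remains good if the field is extended, if a $\K$-embedding of fields is applied to its entries, or if it is multiplied by a non-zero scalar.

\item Let $X^{(1)},\dots,X^{(r)}$ be good lists over $\Omega$, of sizes $m_1,\dots,m_r$. Let $\xi_1,\dots,\xi_r$ belong to $\Omega^*$, and set $X_i:=\bigoplus_j \xi_j X_i^{(j)}$.
The map $Y \mapsto f(X,Y)$ acts on each block of $Y$ separately. On the $(j,j')$-block, it is
$$Y \longmapsto \xi_j^{d-1}\sum_{u,v} f_{ux_dv}\,(\xi_{j'}/\xi_j)^{|v|}\; u(X^{(j)})\,Y\,v(X^{(j')}).$$
The determinant of the sum is a polynomial in $\xi_{j'}/\xi_j$ of degree at most $(d-1)m_jm_{j'}$. It does not vanish at $0$, because $f^\flat(X^{(j)})$ is invertible.
Suppose that $\xi_{j'}/\xi_j$ avoids its roots whenever $j \neq j'$.
Then every matrix whose diagonal blocks are diagonal matrices of $\calS_{m_1}(\Omega),\dots,\calS_{m_r}(\Omega)$ equals $f(X,Y)$ for some $Y$ with trace zero.
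\end{enumerate}

Principle (3) is Proposition 2.1 of \cite{Vitas}, with the degree recorded. We also owe to that article the general plan:
find good lists in some sizes, and then conjugate the target so as to simplify its diagonal blocks.
The use of Weyl matrices for this problem goes back to Dykema and Klep \cite{DK}.

The difficulty is to find good lists of small size. If one evaluates $f$ at Weyl matrices only, then one needs certain sums of roots of unity to be non-zero,
and the coefficients of $f$ can be chosen so as to make them vanish. Instead, we arrange at least three rescaled copies of the Weyl matrices of prime size $p$ along a cycle,
and we leave free one parameter $g$ in the plane $\F_p^2$. It turns out that each Fourier mode rules out at most one line of that plane, and that these lines cannot cover it.
This is done in Section \ref{basicsection}. It works for \emph{every} prime $p \geq 6d$ other than $\ell$, and the conclusion descends to the ground field.

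Finite fields are handled by restriction of scalars (Section \ref{assemblysection}). After this, we can only prescribe diagonal blocks of the form $\lambda I+\mu E_{1,1}$.
We show in Section \ref{reductionsection} that these suffice for all non-scalar matrices. Scalar matrices are dealt with in Section \ref{scalarsection}.

\subsection{The basic lemma}\label{basicsection}

Set $\calI:=\{2,\dots,d-1\}$. Given a family $s=(s_i)_{i \in \calI}$ and a subset $J$ of $\calI$, we write $s^J:=\prod_{i \in J}s_i$.
If $u$ is a word in distinct letters with indices in $\calI$, then $J(u)$ denotes the set of these indices.
To a word $w=x_{i_1}\cdots x_{i_{d-2}}$ with $J(w)=\calI$, we attach the monomial
$$\widehat{w}:=y_{i_1}^0\,y_{i_2}^1 \cdots y_{i_{d-2}}^{d-3}$$
in commuting indeterminates $(y_i)_{i \in \calI}$. Distinct words yield distinct monomials. Set
$$P:=\sum_w f_{x_1wx_d}\,\widehat{w} \qquad \text{and} \qquad Q:=-\sum_{u,v} f_{ux_dx_1v}\,\widehat{vu}.$$
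We have $P \neq 0$. The coefficient of $\widehat{w}$ in $P-Q$ is the cyclic sum of $x_1wx_d$. Hence $P \neq Q$ if $f$ is not a sum of commutators.

\begin{Def}
If $f$ is a sum of commutators, every integer $k \geq 3$ is called \textbf{admissible}.
Otherwise, $k$ is called admissible if $k \in \{3,4,5\}$ and $P^k \neq Q^k$.
\end{Def}

At least two of the integers $3,4,5$ are admissible. Indeed, if $(Q/P)^k=1$ for two coprime values of $k$, then $P=Q$.

\begin{lemma}\label{basic}
Let $k$ be admissible, and let $p \geq 6d$ be a prime that differs from $\ell$ and does not divide $k$. Set $m:=kp$.
Then there is a good list of size $m$ over every extension field of $\K$ that has at least $2md$ elements.
\end{lemma}

\begin{proof}
We work over $\Omega$ until the last step. Let $\zeta \in \Omega$ have order $p$. Indexing rows and columns by $\F_p$, set
$$Z:=\sum_i \zeta^i E_{i,i}, \qquad S:=\sum_i E_{i,i+1}, \qquad W_{(a,b)}:=Z^aS^b.$$
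Then $SZ=\zeta ZS$. For $\gamma$ and $\delta$ in $\F_p^2$, the product $W_\gamma W_\delta$ is a non-zero multiple of $W_{\gamma+\delta}$, and
$$W_\gamma W_\delta=\langle \gamma,\delta\rangle\, W_\delta W_\gamma, \qquad \text{where } \langle (a,b),(a',b')\rangle:=\zeta^{ba'-ab'}.$$

\vskip 2mm
\noindent \textbf{Step 1. The choice of the matrices.} \\
The polynomial $P$ has degree less than $p$ in each variable. So does $P\,(P^k-Q^k)$ if $k \leq 5$.
Hence we can give each $y_i$ a value $\zeta^{a_i}$ in such a way that
\begin{equation}\label{choice}
P(y) \neq 0, \quad \text{and} \quad P(y)^k \neq Q(y)^k \text{ if $f$ is not a sum of commutators.}
\end{equation}
Set $\gamma_i:=(a_i,1)$ for $i \in \calI$, and $\gamma_J:=\sum_{i \in J}\gamma_i$ for $J \subset \calI$. Let $H$ be the inverse of $W_{\gamma_\calI}$.
Denote by $u(W)$ the value of a word $u$ at the matrices $W_{\gamma_i}$. If $J(w)=\calI$, then $w(W)=\widehat{w}(y)\,W_{\gamma_\calI}$. Therefore,
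whenever $J(u)$ and $J(v)$ are complementary in $\calI$,
\begin{equation}\label{rules}
u(W)\,H\,v(W)=\widehat{vu}(y)\,I_p, \qquad \text{while} \qquad u(W)\,Z^c=\zeta^{c|u|}\,Z^c\,u(W)
\end{equation}
for all $c \in \F_p$.

We identify $\Mat_m(\Omega)$ with $\Mat_k(\Omega) \otimes \Mat_p(\Omega)$, the first factor being indexed by $\Z/k\Z$, and we set $T:=\sum_j E_{j,j+1} \in \Mat_k(\Omega)$.
Let $g \in \F_p^2$, and let $t_j=(t_{j,i})_{i \in \calI}$ be a family of non-zero scalars for each $j \in \Z/k\Z$. Set
$$X_1:=T \otimes W_g \qquad \text{and} \qquad X_i:=\Bigl(\sum_j t_{j,i}\,E_{j,j}\Bigr) \otimes W_{\gamma_i} \quad (i \in \calI).$$
For the last variable we use the matrices
$$Y_{j,c}:=E_{j+1,j} \otimes W_g^{-1}Z^cH \qquad (j \in \Z/k\Z,\; c \in \F_p).$$

\vskip 2mm
\noindent \textbf{Step 2. The computation of $f(X,Y_{j,c})$.} \\
Set $z:=\zeta^c$, $\omega:=\langle (c,0),g\rangle$, and define $s_j=(s_{j,i})_{i \in \calI}$ by
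$$s_{j,i}:=\langle g,\gamma_i\rangle\, t_{j+1,i}/t_{j,i}.$$
Consider a word $u\,x_1\,w\,x_d\,v$ and set $J:=J(w)$. In its value at $(X,Y_{j,c})$, the first tensor factor is $t_j^{\calI \setminus J}\,t_{j+1}^J\,E_{j,j}$.
By \eqref{rules}, the second one is
$$u(W)\,W_g\,w(W)\,W_g^{-1}Z^cH\,v(W)=\langle g,\gamma_J\rangle\, z^{|u|+|w|}\,\widehat{vuw}(y)\,Z^c.$$
Next, consider a word $u\,x_d\,w\,x_1\,v$ and set $J:=J(uv)$. The first factor is now $t_j^{\calI \setminus J}\,t_{j+1}^J\,E_{j+1,j+1}$.
Since $Z^cH\,w(W)$ is a multiple of $W_{(c,0)-\gamma_J}$, the second one is
$$u(W)\,W_g^{-1}Z^cH\,w(W)\,W_g\,v(W)=\omega\,\langle g,\gamma_J\rangle\, z^{|u|}\,\widehat{wvu}(y)\,Z^c.$$
This leads us to introduce the polynomials
\begin{align*}
\alpha(z,s) & :=\sum_{u,w,v} f_{ux_1wx_dv}\;\widehat{vuw}(y)\,z^{|u|+|w|}\,s^{J(w)}, \\
\beta(z,s) & :=-\sum_{u,w,v} f_{ux_dwx_1v}\;\widehat{wvu}(y)\,z^{|u|}\,s^{J(uv)},
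\end{align*}
and to write $\alpha_c(s):=\alpha(\zeta^c,s)$ and $\beta_c(s):=\beta(\zeta^c,s)$. We have obtained
\begin{equation}\label{formula}
f(X,Y_{j,c})=t_j^\calI\,\bigl(\alpha_c(s_j)\,E_{j,j}-\omega\,\beta_c(s_j)\,E_{j+1,j+1}\bigr) \otimes Z^c.
\end{equation}
The following facts will be used.
\begin{enumerate}[(i)]
\item The polynomials $\alpha$ and $\beta$ do not depend on $g$. They have degree at most $1$ in each $s_i$ and at most $d-2$ in $z$.
\item The coefficient of $s^\calI$ in $\alpha_c$ is $\zeta^{c(d-2)}P(y)$, which is non-zero. The one in $\beta_0$ is $Q(y)$.
\item As the $t_j$ vary, $(s_j)_{j \in \Z/k\Z}$ takes all the values in $\bigl((\Omega^*)^\calI\bigr)^k$ whose componentwise product is
$h:=\bigl(\langle g,\gamma_i\rangle^k\bigr)_{i \in \calI}$.
\end{enumerate}
The matrices $E_{j,j} \otimes Z^c$ form a basis of the space of diagonal matrices. By \eqref{formula}, the map $Y \mapsto f(X,Y)$ splits into $p$ linear maps
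between $k$-dimensional spaces, one for each $c$. Up to a non-zero factor, the determinant of the one with index $c$ is
$$\Delta_{c,g}:=\prod_j \alpha_c(s_j)-\omega^k\prod_j \beta_c(s_j).$$
We say that $g$ is \textbf{exceptional} for $c$ if $\Delta_{c,g}$ vanishes for all choices of the $t_j$.

\vskip 2mm
\noindent \textbf{Step 3. The exceptional values of $g$.} \\
Fix $c$, and assume that some $g$ is exceptional for it. Then the rational function $\rho:=\beta_c/\alpha_c$ is non-zero and, by (iii),
$$\rho(s_0)^{-1}=\omega^k\,\rho(s_1) \cdots \rho(s_{k-2})\;\rho\Bigl(\frac{h}{s_0s_1 \cdots s_{k-2}}\Bigr)$$
identically in $s_0,\dots,s_{k-2}$. Here we use $k \geq 3$: given any value of $s_0$ in the torus $(\Omega^*)^\calI$, one can choose $s_1,\dots,s_{k-2}$
so that all the factors on the right are defined and non-zero there. Thus $\rho$ has neither zeros nor poles on the torus.
It is therefore a unit of the ring of Laurent polynomials, that is, $\rho=\theta_c\prod_i s_i^{\mu_i}$ with $\theta_c \in \Omega^*$ and $\mu_i \in \Z$.

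By (ii), the monomial $\prod_i s_i^{\mu_i+1}$ occurs in $\beta_c$. By (i), each $\mu_i$ equals $0$ or $-1$. Hence there is a subset $J_c$ of $\calI$ such that
\begin{equation}\label{monomial}
s^{J_c}\,\beta_c=\theta_c\,\alpha_c.
\end{equation}
Neither $\theta_c$ nor $J_c$ depends on $g$. Set $\delta_c:=(c,0)+\gamma_{J_c}$.
Substituting \eqref{monomial} into $\Delta_{c,g}$, we see that an element $g$ of $\F_p^2$ is exceptional for $c$ if and only if
\begin{equation}\label{line}
\theta_c^k\,\langle \delta_c,g\rangle^k=1.
\end{equation}
The second coordinate of $\delta_c$ is the class of $\# J_c$, and $\# J_c<p$. Thus $\delta_c \neq 0$ unless $c=0$ and $J_c=\emptyset$.
When $\delta_c \neq 0$, equation \eqref{line} defines an affine line of $\F_p^2$, since $p$ does not divide $k$.

If $c=0$ and $J_0=\emptyset$, then $\theta_0=Q(y)/P(y)$ by (ii), and \eqref{line} reads $Q(y)^k=P(y)^k$. By \eqref{choice}, this requires $f$ to be a sum of commutators.

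To sum up, the set of exceptional values for $c$ is empty or is a line, except perhaps when $c=0$ and $f$ is a sum of commutators.

\vskip 2mm
\noindent \textbf{Step 4. The choice of $g$.} \\
\textbf{Case 1.} $f$ is a sum of commutators. \\
As $p-1$ lines cannot cover $\F_p^2$, some $g$ is exceptional for no $c \neq 0$.
Choose the $t_j$ so that $\Delta_{c,g} \neq 0$ for all $c \neq 0$, and $\alpha_0(s_j) \neq 0$ for all $j$.
By \eqref{formula}, the map with index $0$ has rank at least $k-1$. Hence the matrices $f(X,Y_{j,c})$ span a space of dimension at least $m-1$.

\vskip 2mm
\noindent \textbf{Case 2.} $f$ is not a sum of commutators. \\
We claim that some $g$ is exceptional for no $c$. Otherwise, each $c$ yields a line and these $p$ lines cover $\F_p^2$.
They are then pairwise disjoint, and hence parallel. So all the vectors $\delta_c$ are multiples of $\delta_0$, whose second coordinate is non-zero.
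Consequently $J_c=J_{c'}$ implies $\delta_c=\delta_{c'}$, and hence $c=c'$.

Now, choose $J \subset \calI$ maximal for inclusion such that the coefficient of $s^J$ in $\beta(z,s)$ is a non-zero polynomial in $z$.
This polynomial has degree at most $d-2$, so it is non-zero at $\zeta^c$ for at least two values of $c$.
For these values, $s^J$ is maximal for divisibility among the monomials of $\beta_c$.
By \eqref{monomial} and (ii), the only such monomial is $s^{\calI \setminus J_c}$. Thus $J_c=\calI \setminus J$ for two values of $c$, a contradiction.

We can therefore choose $g$ and the $t_j$ so that no $\Delta_{c,g}$ vanishes. Then the matrices $f(X,Y_{j,c})$ span a space of dimension $m$.

\vskip 2mm
In both cases, we can require in addition that $f^\flat(X)$ be invertible. Indeed,
$$f^\flat(X)=\Bigl(\sum_j \varphi_j\,E_{j,j+1}\Bigr) \otimes W_{g+\gamma_\calI},$$
where $\varphi_j$ is a polynomial in $t_j$ and $t_{j+1}$ in which the coefficient of $t_{j+1}^\calI$ is a non-zero multiple of $P(y)$.

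\vskip 2mm
\noindent \textbf{Step 5. Descent.} \\
Write $g=(a,b)$, and consider the commuting permutation matrices
$$\Pi_1:=T \otimes S^b, \qquad \Pi_i:=I_k \otimes S \quad (i \in \calI), \qquad \Pi_d:=(\Pi_1 \cdots \Pi_{d-1})^{-1}.$$
Each of them has zero diagonal. Let $\calD$ be the space of diagonal matrices of size $m$, and set $\calE:=\calD\Pi_1 \times \cdots \times \calD\Pi_{d-1}$.
These spaces have bases made of matrix units, so they make sense over any field.
For every $X \in \calE$, the map $Y \mapsto f(X,Y)$ sends $\calD\Pi_d$ into $\calD \cap \calS_m$.
Viewed as a map to $\calD$, its matrix has entries that are polynomials of degree at most $d-1$ in $X$, with coefficients in $\K$.

The list found in Step 4 belongs to $\calE$, and the $Y_{j,c}$ belong to $\calD\Pi_d$.
Hence some minor of size $\dim(\calD \cap \calS_m)$ is a non-zero polynomial on $\calE$, and so is $\det f^\flat(X)$.
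Their product has degree less than $2md$. Over any extension field of $\K$ with at least $2md$ elements, it is non-zero at some point of $\calE$. This point is a good list.
\end{proof}

\subsection{Assembling the blocks}\label{assemblysection}

\begin{Def}
A decomposition $n=n_1+\cdots+n_r$ is \textbf{suitable} if each $n_j$ can be written $e_jk_jp_j$, where $(k_j,p_j)$ satisfies the assumptions of Lemma \ref{basic} and:
\begin{itemize}
\item if $\K$ is infinite, $e_j=1$;
\item if $\K$ is finite with $q$ elements, $e_j$ is a prime other than $\ell$, and $q^{e_j-1} \geq n^3$.
\end{itemize}
\end{Def}

\begin{lemma}\label{assembly}
Let $n=n_1+\cdots+n_r$ be a suitable decomposition, and let $A \in \Mat_n(\K)$.
Assume that, for every $j$, the $j$-th diagonal block of $A$ has the form $\lambda I_{n_j}+\mu_jE_{1,1}$ and belongs to $\calS_{n_j}(\K)$.
Then $A \in f(\slie_n(\K))$.
\end{lemma}

\begin{proof}
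If $\K$ is infinite, we take good lists over $\K$ from Lemma \ref{basic}, and we apply principle (3) with the $\xi_j$ in $\K^*$. Principle (2) concludes.

Assume now that $\# \K=q$. Set $m_j:=k_jp_j$, and let $\LL_j$ be the extension of $\K$ of degree $e_j$.
As $\# \LL_j \geq 2n^3 \geq 2m_jd$, there is a good list $X^{(j)}$ of size $m_j$ over $\LL_j$.
The $\K$-linear map
$$\pi_j : (v_1,\dots,v_{m_j}) \longmapsto \bigl(e_j^{-1}\Tr_{\LL_j/\K}(v_1),0,\dots,0\bigr)$$
is an idempotent of rank $1$ on $\LL_j^{m_j}$. We identify $\LL_j^{m_j}$ with $\K^{n_j}$ in such a way that $\pi_j$ becomes $E_{1,1}$.
Given elements $\xi_j \in \LL_j^*$, we view $X_i:=\bigoplus_j \xi_jX_i^{(j)}$ as a matrix of $\Mat_n(\K)$.

After scalars are extended to $\Omega$, the space $\LL_j^{m_j}$ splits into copies of $\Omega^{m_j}$ indexed by the $\K$-embeddings $\sigma$ of $\LL_j$ into $\Omega$.
In the resulting basis,
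$$X_i=\bigoplus_{j,\sigma} \sigma(\xi_j)\,\sigma\bigl(X_i^{(j)}\bigr).$$
In particular, $X_i$ has trace zero. The diagonal block of $A$ with index $(j,\sigma)$ is $\lambda I_{m_j}+e_j^{-1}\mu_jE_{1,1}$.
It is diagonal, and its trace is $e_j^{-1}(n_j\lambda+\mu_j)$, so it belongs to $\calS_{m_j}(\Omega)$.
By principles (3) and (2), it remains to choose the $\xi_j$ so that, for all distinct indices $(j,\sigma)$ and $(j',\sigma')$,
the ratio $\sigma'(\xi_{j'})/\sigma(\xi_j)$ avoids a given set of at most $(d-1)m_jm_{j'}$ elements.

Pick the $\xi_j$ independently and uniformly at random. If $j \neq j'$, the ratio takes a given value with probability at most $1/(q^{e_j}-1)$.
If $j=j'$, the map $\xi \mapsto \sigma'(\xi)/\sigma(\xi)$ is a group homomorphism whose kernel is $\K^*$, because $e_j$ is prime.
The probability is then at most $(q-1)/(q^{e_j}-1)$. Both bounds are at most $q^{1-e_j} \leq n^{-3}$.
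Summing over all pairs of indices, we find that the probability of failure is at most $(d-1)\,n^2\,n^{-3}<1$.
\end{proof}

To find suitable decompositions, we use the following form of Vinogradov's three primes theorem, which is contained in \cite[Theorem 1.1]{MMS}:
\emph{there is an integer $N_0$ such that every odd integer $N \geq N_0$ is the sum of three primes that lie in $[N/4,N/2]$.}

\begin{lemma}\label{primes}
There is an absolute constant $C_0$ such that, for all $x \geq 1$, every integer $N \geq C_0x$ is a sum of primes that lie in $[x,C_0x]$ and differ from $\ell$.
\end{lemma}

\begin{proof}
Let $M \geq \max(N_0,4x)$ be an odd integer, and let $N \geq 2M$. By subtracting $M$ repeatedly, one writes $N$ as a sum of odd integers of $[M,3M]$.
Hence $N$ is a sum of primes of $[M/4,3M/2]$. Apply this to the least possible value $M_0$ of $M$, and to $7M_0$.
The two intervals obtained are disjoint, so one of them does not contain $\ell$. It suffices to have $C_0x \geq 14M_0$, which holds for $C_0:=14(N_0+6)$.
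\end{proof}

From now on, we set $E:=1$ if $\K$ is infinite, and $E:=5+\lceil 3\log_q n\rceil$ if $\K$ has $q$ elements.

\begin{lemma}\label{partition}
There is an absolute constant $C_1$ with the following property. Let $h:=1$; if $f$ is a sum of commutators and $\ell$ divides $n$, we also allow $h:=\ell$.
Assume that
\begin{equation}\label{size}
n \geq C_1\,h\,E\,(d+E).
\end{equation}
Then $n$ has a suitable decomposition in which each $n_j$ is a multiple of $h$ and is at most $n/2000$.
\end{lemma}

\begin{proof}
Let $k$ and $k'$ be distinct admissible elements of $\{3,4,5\}$. If $\K$ is infinite, set $e=e':=1$.
Otherwise, Bertrand's postulate yields three primes in $(E,8E]$, and we let $e$ and $e'$ be two of them that differ from $\ell$.
The integers $u:=ek$ and $u':=e'k'$ are coprime and at most $40E$.

Set $L:=\lceil 6C_0d\rceil$. For $C_1$ large enough, \eqref{size} gives $n/h \geq (u+u')L+uu'$.
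Hence $n/h=uN+u'N'$ for some integers $N \geq L$ and $N' \geq L$.
By Lemma \ref{primes}, both $N$ and $N'$ are sums of primes of $[6d,6C_0d]$ other than $\ell$.
Thus $n$ is a sum of terms of the form $e\,(hk)\,p$ or $e'\,(hk')\,p$, where $p$ is such a prime. This decomposition is suitable.
Its terms are at most $240\,C_0\,hEd$, which is at most $n/2000$ for $C_1$ large enough.
\end{proof}

\subsection{Reduction to the case when the diagonal blocks are almost scalar}\label{reductionsection}

The next result does not involve $f$. It is a block version of Fillmore's theorem.

\begin{lemma}\label{reduction}
Let $n=n_1+\cdots+n_r$, with $1 \leq n_j \leq n/2000$ for all $j$. Let $A \in \Mat_n(\K)$ be non-scalar, and let $\tau_1,\dots,\tau_r$ be scalars with sum $\tr A$.
Then there is a scalar $\lambda$ such that $A$ is similar to a matrix whose $j$-th diagonal block is $\lambda I_{n_j}+(\tau_j-n_j\lambda)E_{1,1}$ for all $j$.
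\end{lemma}

\begin{proof}
The invariant factors of $A$ that have degree $1$ are all equal. Write them $t-\lambda$, and take $\lambda:=0$ if there is none.
Set $N:=A-\lambda I_n$ and $\mu_j:=\tau_j-n_j\lambda$. We must conjugate $N$ into a matrix with diagonal blocks $\mu_jE_{1,1}$.

By the rational canonical form and Lemma \ref{fiedler}, we may assume that $N=N' \oplus 0$,
where $N'$ is a non-empty direct sum of cyclic matrices, each of size at least $2$ and of width at most $2$.

\vskip 2mm
\noindent \textbf{Step 1.} \emph{We can make $N$ have width less than $50$, with all its diagonal entries zero except perhaps the first one.}

Let $J$ be an interval of at least $11$ indices of $N'$. We claim that $N_J$ is non-scalar.
Otherwise $J$ includes none of the cyclic blocks. It then meets at most two of them, and so it contains six consecutive indices of a single one.
The two middle indices yield linearly independent eigenvectors of that block for the same eigenvalue, which is impossible for a cyclic matrix.

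Cut the indices of $N'$ into consecutive intervals $J_1,\dots,J_s$ with lengths between $11$ and $21$; if $N'$ has size less than $11$, take a single interval.
Set $\eta_i:=\sum_{j \geq i}\tr N_{J_j}$, so that $\eta_{s+1}=0$.
By Lemma \ref{fillmore}, a block-diagonal conjugation turns the diagonal of each $N_{J_i}$ into $(\eta_i,0,\dots,0,-\eta_{i+1})$.
For each $i \geq 2$ with $\eta_i \neq 0$, we now have three consecutive diagonal entries $-\eta_i,\eta_i,0$.
The corresponding principal submatrices are non-scalar, have trace zero, and lie on disjoint sets of indices.
A second block-diagonal conjugation makes their diagonals zero. The width is then at most $2+2\cdot 20+2\cdot 2=46$.

\vskip 2mm
\noindent \textbf{Step 2.} \emph{Larger diagonal blocks of bounded rank.}

Since $r \geq 2000$, we can split $\{1,\dots,r\}$ into sets $G_1,\dots,G_b$, each having between $9$ and $17$ elements.
Set $M_i:=\sum_{j \in G_i}n_j$, so that $M_i \leq n/100$.
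List the integers $1,\dots,n$ one residue class modulo $50$ after another, each class in increasing order.
Cut this list into consecutive segments $U_1,\dots,U_b$ of lengths $M_1,\dots,M_b$.

Two distinct elements of a segment differ by at least $50$. This is clear if they lie in the same class.
Otherwise, as each class has more than $n/100$ elements, the segment consists of the last $a$ elements of one class and the first $a'$ elements of the next one.
The former exceed $n-50a$, the latter are at most $50a'$, and $n-50(a+a') \geq n/2 \geq 50$.
By Step 1, all the entries of the matrices $N_{U_i}$ are therefore zero, except perhaps the $(1,1)$-entry of $N$.

Choose a set $\Sigma$ with exactly two elements in each $U_i$, as follows. If the $(1,1)$-entry of $N$ is non-zero, we require that $1 \in \Sigma$.
Otherwise we require that $\Sigma$ contain both indices of some non-zero entry of $N$. In either case $N_\Sigma$ is non-scalar and has trace $\tr N$.
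By Lemma \ref{fillmore}, after a conjugation that only involves the indices in $\Sigma$, the two diagonal entries in $\Sigma \cap U_i$ are $1$ and $-1+\sum_{j \in G_i}\mu_j$.
The entries with no index in $\Sigma$ have not changed.
Hence $R_i:=N_{U_i}$ is now a non-zero matrix of rank at most $4$, and its trace is $\sum_{j \in G_i}\mu_j$.

\vskip 2mm
\noindent \textbf{Step 3.} \emph{Conclusion.}

Fix $i$. The sum of $\im R_i$ and of a complement of $\Ker R_i$ has dimension at most $8$. It is stable under $R_i$, and it has a complement included in $\Ker R_i$.
As $\# G_i \geq 9$, it follows that $R_i$ is similar to $B \oplus 0$, where $B$ has size $\# G_i$ and is non-zero and singular.
By Lemma \ref{fillmore}, we may assume that the diagonal of $B$ is $(\mu_j)_{j \in G_i}$.
We distribute the basis vectors into blocks of sizes $n_j$, for $j \in G_i$, so that each block starts with the corresponding index of $B$ and contains no other index of $B$.
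The diagonal blocks of $R_i$ are then the matrices $\mu_jE_{1,1}$. Doing so for every $i$ and reordering the blocks completes the proof.
\end{proof}

\subsection{The case of scalar matrices in positive characteristic}\label{scalarsection}

The matrix $I_n$ has trace zero when $\ell$ divides $n$. If $\ell$ is large, it may have no smaller diagonal block with trace zero, so that a separate argument is needed.

\begin{lemma}\label{scalar}
Assume that $\ell>0$. Let $m=\ell^rm'$, where $r \geq 1$ and $\ell$ does not divide $m'$.
Assume that $m>d$ and that $\K$ contains a root of unity of order $m'$. Then $I_m \in f(\slie_m(\K))$.
\end{lemma}

\begin{proof}
We have $f(E_{1,2},\dots,E_{d,d+1})=f_{x_1\cdots x_d}\,E_{1,d+1}$. Hence $f(\slie_m(\K))$ contains all the nilpotent matrices of rank $1$.
These span $\slie_m(\K)$, which contains $I_m$.

Write $\Mat_m(\K)=\Mat_\ell(\K)^{\otimes r} \otimes \Mat_{m'}(\K)$. The Weyl matrices $Z^aS^b$ of size $m'$ define a grading of this algebra by $(\Z/m'\Z)^2$.
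Its component of degree $0$ is $\Mat_\ell(\K)^{\otimes r} \otimes I_{m'}$, and $\slie_m(\K)$ is a graded subspace.
By multilinearity, there are homogeneous matrices $X_1,\dots,X_d$ with trace zero such that $f(X_1,\dots,X_d)$ is non-zero and has degree $0$.

The algebra $\Mat_\ell(\K)$ is generated by the operators $t$ and $d/dt$ on $\K[t]/(t^\ell)$. They are nilpotent and their commutator is scalar.
The $r$ tensor factors thus provide $2r$ inner derivations of $\Mat_m(\K)$ that commute, are nilpotent, preserve degrees and take their values in $\slie_m(\K)$.
Suppose that one of them, say $\partial$, does not annihilate $f(X_1,\dots,X_d)$. Since
$$\partial f(X_1,\dots,X_d)=\sum_i f(X_1,\dots,\partial X_i,\dots,X_d),$$
we can replace some $X_i$ with $\partial X_i$ and still have a non-zero value of degree $0$.
This cannot be repeated forever, because all sufficiently long products of our derivations vanish.
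We end up with a non-zero value that belongs to the center of $\Mat_\ell(\K)^{\otimes r} \otimes I_{m'}$, and hence is scalar.
\end{proof}

\subsection{Conclusion}

First, we check that \eqref{size} holds in the cases where we need it. We claim that, if the absolute constant $C$ is large enough, then:
\begin{enumerate}[(i)]
\item \eqref{size} holds with $h=1$ if $n \geq Cd$ and either $\K$ is infinite or $\ell>d$;
\item \eqref{size} holds with $h=\ell$, and hence with $h=1$, if $n \geq Cd^2$ and $0<\ell \leq d$.
\end{enumerate}
For infinite fields this is clear, since $E=1$. Let $\K$ be finite, so that $E \leq 6+3\log_\ell n$.
Write $n=\nu d$ in case (i) and $n=\nu d^2$ in case (ii), and set $\Lambda:=12+3\log_2 \nu$.
In case (i) we have $E \leq \Lambda$, whence $E(d+E) \leq 2\Lambda^2d$.
In case (ii) we have $E \leq \Lambda\log_\ell d$ and $\ell\log_\ell d \leq 2d$, whence $\ell E(d+E) \leq 4\Lambda^2d^2$.
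So it suffices to choose $C$ such that $\nu \geq 4C_1\Lambda^2$ for all $\nu \geq C$. We also take $C \geq 2$.

Now, assume that (a) or (b) of Theorem \ref{main} holds, and let $A \in \calS_n(\K)$. We must prove that $A \in f(\slie_n(\K))$.
By the above, \eqref{size} holds with $h=1$, and Lemma \ref{partition} yields a suitable decomposition of $n$ whose terms are at most $n/2000$.

\vskip 2mm
\noindent \textbf{Case 1.} $A$ is non-scalar. \\
Apply Lemma \ref{reduction} with $(\tau_1,\dots,\tau_r):=(\tr A,0,\dots,0)$. The matrix obtained satisfies the assumptions of Lemma \ref{assembly}, and we are done.
By (i), this argument also proves the last statement of Theorem \ref{main}.

\vskip 2mm
\noindent \textbf{Case 2.} $A$ is scalar. \\
If $A=0$ or if $f$ is not a sum of commutators, Lemma \ref{assembly} applies directly.
Otherwise $\ell>0$, the prime $\ell$ divides $n$, and we may assume that $A=I_n$.
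\begin{itemize}
\item If $\K$ is algebraically closed, we apply Lemma \ref{scalar} with $m=n$.
\item If $\ell>d$, we apply Lemma \ref{scalar} with $m=\ell$, and we take the direct sum of $n/\ell$ copies of the solution.
\item In the remaining case, $\ell \leq d$ and $n \geq Cd^2$. By (ii) and Lemma \ref{partition}, there is a suitable decomposition of $n$ whose terms are multiples of $\ell$.
The diagonal blocks of $I_n$ then have trace zero, and Lemma \ref{assembly} applies.
\end{itemize}
Theorem \ref{main} is proved.

\section{The case of cyclic matrices}

Here we prove Theorem \ref{cyclictheo}. As before, we assume that $f_{x_1 \cdots x_d} \neq 0$. This time, the variable that we solve for lies in the middle of the word.
Set $s:=\lceil (d+1)/4\rceil$, and choose an index $a$ such that $a-1 \leq 2s-1$ and $d-a \leq 2s-1$.

\begin{lemma}\label{middle}
Let $m \geq s$ and $m' \geq s$. The determinant of the endomorphism
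$$\Phi : Y \longmapsto \sum_{u,v} f_{ux_av}\;u(X)\,Y\,v(X')$$
of the space of $m$ by $m'$ matrices is a non-zero polynomial in $X \in \Mat_m(\K)^{d-1}$ and $X' \in \Mat_{m'}(\K)^{d-1}$.
\end{lemma}

\begin{proof}
Let $S$ and $S'$ be the cyclic shift matrices of sizes $m$ and $m'$. For $i<a$, take $X'_i:=0$, and let $X_i$ be $D_i$ if $i$ is odd and $D_iS$ if $i$ is even.
For $i>a$, take $X_i:=0$, and let $X'_i$ be $D_i$ if $i-a$ is odd and $D_iS'$ if $i-a$ is even. Here the $D_i$ are diagonal matrices with indeterminate entries.

The only terms that remain in $\Phi$ are those in which $u$ is a rearrangement of $x_1 \cdots x_{a-1}$ and $v$ is a rearrangement of $x_{a+1} \cdots x_d$.
Hence $\Phi(E_{i,j})=\varphi_{i,j}\,E_{i',j'}$, where $(i,j) \mapsto (i',j')$ is a translation of $\Z/m\Z \times \Z/m'\Z$ and $\varphi_{i,j}$ is a polynomial.

The staircase $E_{1,1},E_{1,2},E_{2,2},E_{2,3},\dots$, cut after at most $2s-1$ terms, involves at most $s$ indices, and its terms have a non-zero product in only one order.
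Specialize $X_1,\dots,X_{a-1}$ to a translate of this staircase that ends at $i$, and $X'_{a+1},\dots,X'_d$ to one that starts at $j$.
Then $\varphi_{i,j}$ takes the value $f_{x_1 \cdots x_d}$. So no $\varphi_{i,j}$ is the zero polynomial, and $\det \Phi \neq 0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cyclictheo}]
Let $A \in \slie_n(\K)$ be cyclic. By Lemma \ref{fiedler}, we may assume that $A$ has width at most $2$ and zero diagonal.
Grouping the indices by their residues modulo $3$, we obtain a block matrix whose three diagonal blocks are zero and have sizes at least $s$.
Take block-diagonal matrices for all the variables except $x_a$.
Since $\K$ is infinite, Lemma \ref{middle} allows us to choose them so that $f$, as a function of $x_a$, is bijective on each one of the six off-diagonal blocks.
Hence $A$ is a value of $f$.

Finally, the Zariski closure of $f(\Mat_n(\K))$ is irreducible. It includes the hyperplane $\slie_n(\K)$, in which the cyclic matrices are dense.
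It is therefore equal to that hyperplane or to $\Mat_n(\K)$.
\end{proof}

\end{document}
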